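\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\hub}{\operatorname{hub}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\EP}{Erd\H os-P\'osa property}
\newcommand{\claim}[2]{\begin{equation}\label{#1}\begin{minipage}[c]{0.85\textwidth}\em #2\end{minipage}\end{equation}}

\title{Edge-disjoint minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Robertson and Seymour, one can decide in cubic time whether a graph contains $k$ vertex-disjoint $H$-minors, for fixed $k$ and $H$. We prove an edge analogue: for every $k$ and every graph $H$, planar or not, the existence of $k$ edge-disjoint $H$-minors can be decided in time $O(n^5)$. The same holds for subdivisions and for linkages. The algorithm rests on a structure theorem: edge-disjoint minors can always be chosen so that the vertices they share are cut off from every large tangle by a bounded number of vertices.
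\end{abstract}

\section{Introduction}

Most packing problems in graphs have a vertex version and an edge version. For paths the difference is slight, as the line graph reduces the second to the first. For minors it is not.

An \emph{$H$-expansion} is a graph with an $H$-minor. When does a graph contain $k$ vertex-disjoint $H$-expansions? Robertson and Seymour gave two answers. The first is approximate and holds for planar $H$: the only obstacle is a vertex set of bounded size that meets all $H$-expansions~\cite{RS86}. This is the \EP. The second is exact and holds for all~$H$.

\begin{theorem}[Robertson and Seymour \cite{RS95}]\label{thm:RS}
For all $k$ and $H$, it can be decided in time $O(n^3)$ whether an $n$-vertex graph contains $k$ vertex-disjoint $H$-expansions.
\end{theorem}

Bruhn, Heinlein and Joos~\cite{BHJ} showed that the first answer has no edge analogue, not even if $H$ is a tree or a ladder; see~\cite{BS,SU} for further examples. They traced the failure to \emph{edge-disjoint linkages}, in which some pairs of paths have to be vertex-disjoint while others only have to be edge-disjoint. Thus small hitting sets do not explain why a graph lacks $k$ edge-disjoint $H$-expansions, and one may wonder whether anything does.

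\begin{question}
Does Theorem~\ref{thm:RS} have an edge analogue?
\end{question}

For planar $H$ this is easy. Either the treewidth is large and there are even $k$ vertex-disjoint $H$-expansions, or Courcelle's theorem~\cite{Cou} applies. For general~$H$ we know of no earlier polynomial-time algorithm, even for $k=2$. The graph minor theorem does not provide one, since contracting an edge may create a packing. For example, take two copies of $K_5$ with one common vertex, and split this vertex into two adjacent vertices, each with two neighbours in either copy. The resulting graph has no two edge-disjoint $K_5$-expansions.

We answer the question for all graphs.

\begin{theorem}\label{thm:main}
For all graphs $H_1,\dots,H_k$ there is an algorithm that decides in time $O(n^5)$ whether an $n$-vertex graph contains edge-disjoint subgraphs $G_1,\dots,G_k$ such that $G_i$ is an $H_i$-expansion for every $i$. The same holds with subdivisions in place of expansions.
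\end{theorem}

We also solve the underlying linkage problem.

\begin{theorem}\label{thm:paths}
For every $\ell$ there is an algorithm that, given an $n$-vertex graph and $\ell$ coloured pairs of vertices, decides in time $O(n^5)$ whether the pairs can be joined by edge-disjoint paths such that paths of the same colour are vertex-disjoint.
\end{theorem}

With one colour this is the disjoint paths problem, and with $\ell$ colours it is the edge-disjoint paths problem. Both theorems are non-uniform: we prove that an algorithm exists for each choice of the parameters.

The reason for these results is structural. Edge-disjoint expansions may be forced to share arbitrarily many vertices, for instance if they all have to pass through a long chain of small separators. We show that small separators are the only cause.

\begin{theorem}\label{thm:structure}
For all $k$ and $H$ there is a $\theta$ with the following property. If a graph $G$ contains $k$ edge-disjoint $H$-expansions, then these can be chosen such that
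\begin{enumerate}[\rm (i)]
\item every tangle of order $\theta$ in $G$ has a small side that contains all vertices lying in more than one of them; and
\item their union has treewidth at most $\theta$.
\end{enumerate}
The same holds for subdivisions of $H$.
\end{theorem}

The closest earlier results are the algorithms for disjoint paths and minors~\cite{RS95,RS09,RS12} and for subdivisions and immersions~\cite{GKMW}; see~\cite{CGKTW,Huy} for recent developments. Each of these deals with a single kind of disjointness. Schrijver~\cite{Sch} solved a path problem in which only prescribed pairs of paths need to be disjoint, for digraphs on a fixed surface.

The usual approach reroutes paths through a wall. This changes which path uses which piece of the graph outside the wall, and so two pieces that share a vertex may end up with the same colour. The main new step, in Section~\ref{sec:shallow}, is to find places at which all such changes of colour can be undone. We carry it out in an idealised setting, in which part of the graph is replaced by a surface where paths may be drawn freely. In Sections~\ref{sec:clique} and~\ref{sec:wall} we return to the graph.

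\section{Linkages}

All graphs are finite, and input graphs are simple. \emph{Disjoint} means vertex-disjoint, and a \emph{linkage} is a set of disjoint paths. A \emph{tangle of order $\theta$} in $G$ contains exactly one of $(A,B)$ and $(B,A)$ for every separation of order less than $\theta$, in such a way that $G$ is not the union of three graphs $G[A]$ with $(A,B)$ in the tangle. These sets $A$ are its \emph{small sides}.

A family $S$ of coloured paths is \emph{proper} if its paths are edge-disjoint and paths of equal colour are disjoint. A \emph{hub} of $S$ is a vertex on at least two of the paths, and $\hub(S)$ is the set of hubs. An \emph{$\ell$-task} is a list of at most $\ell$ coloured pairs $(s_i,t_i)$ of vertices, the \emph{terminals}, which need not be distinct. A \emph{routing} is a proper family consisting of an $s_i$--$t_i$-path of the given colour for each $i$. We call $i$ the \emph{label} of this path. We always assume that $\ell\ge2$.

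All our results follow from the next theorem.

\begin{theorem}\label{thm:hubs}
For every $\ell$ there is a $\theta$ with the following property. Let $S$ be a routing of an $\ell$-task in a graph $G$ such that $\hub(S)$ is inclusion-minimal. Then every tangle of order $\theta$ in $G$ has a small side that contains $\hub(S)$.
\end{theorem}

\subsection{The algorithm}

A graph is \emph{$(s,c)$-unbreakable} if every separation $(A,B)$ of order at most $c$ satisfies $|A\setminus B|\le s$ or $|B\setminus A|\le s$. The following two theorems both allow a fixed number of distinguished vertices.

\begin{theorem}[Lokshtanov, Ramanujan, Saurabh and Zehavi \cite{LRSZ}]\label{thm:LRSZ}
For every property expressible in counting monadic second-order logic and every $c$ there is an $s$ such that the following holds. If the property can be decided in time $O(n^5)$ on $(s,c)$-unbreakable graphs, then it can be decided in time $O(n^5)$ on all graphs.
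\end{theorem}

\begin{theorem}[Grohe, Kawarabayashi, Marx and Wollan \cite{GKMW}]\label{thm:GKMW}
For every rooted graph $F$, it can be decided in time $O(n^3)$ whether a rooted graph contains a subdivision of $F$ that respects the roots.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:paths} and~\ref{thm:structure}, assuming Theorem~\ref{thm:hubs}]
For every $H$ there are finitely many $H$-expansions such that every $H$-expansion contains a subdivision of one of them. So it suffices to treat subdivisions.

Let $G_1,\dots,G_k$ be edge-disjoint subdivisions of $H_1,\dots,H_k$ in $G$. For each $i$, delete from $G$ the edges of $G_i$ that are incident with a branch vertex of $G_i$. What is left of $G_i$ is a linkage, in which the branch vertices are trivial paths; give it colour $i$. We obtain a routing of a task of bounded size. Every routing of this task extends to edge-disjoint subdivisions whose shared vertices are the hubs. Hence Theorem~\ref{thm:hubs} gives Theorem~\ref{thm:structure}~(i). Here $\theta$ has to be increased by a constant, since a separation remains one in $G$ if we add the ends of the deleted edges to both sides.

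If the union of these subdivisions contained a huge wall, then (i), applied to the tangle of the wall, would yield a row without shared vertices. All vertices of degree~$3$ on this row would be branch vertices of the subdivisions, and there are too few of these. The grid theorem~\cite{RS86} now gives (ii).

The properties in Theorems~\ref{thm:main} and~\ref{thm:paths} are expressible in monadic second-order logic with edge sets. By Theorem~\ref{thm:LRSZ} we may assume that $G$ is $(s,\theta)$-unbreakable for a constant $s$, and that it has more than $3(s+\theta)$ vertices. The separations $(A,B)$ of order less than $\theta$ with $|A\setminus B|\le s$ then form a tangle. So if the required subdivisions or paths exist, they can be chosen with at most $s+\theta$ shared vertices. Their union is then a subdivision of one of finitely many (rooted) graphs that are themselves positive instances. We test for each of these with Theorem~\ref{thm:GKMW}.
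\end{proof}

\subsection{Two rerouting lemmas}

Both lemmas adapt classical arguments. The first uses stable matchings~\cite{GS} to splice paths, as in~\cite{CHR}. The second is the alternating path argument behind K\H onig's edge-colouring theorem.

\begin{lemma}\label{lem:exit}
Let $P_1,\dots,P_m$ be a proper family of directed paths, and let $\cQ$ be a set of disjoint directed paths such that each $P_i$ meets at least $m$ of them. Then there are distinct $Q_1,\dots,Q_m\in\cQ$ and a proper family $P_1',\dots,P_m'$, with the same colours and no new hubs, such that $P_i'$ is an initial segment of $P_i$ followed by a final segment of $Q_i$.
\end{lemma}

\begin{proof}
Form a bipartite multigraph with one edge between $P_i$ and $Q\in\cQ$ for each of their common vertices. Let $P_i$ prefer earlier vertices and $Q$ later ones, with ties broken arbitrarily, and take a stable matching. If $P_i$ were unmatched, then $m$ paths of $\cQ$ would be matched to the other $m-1$ paths. So $P_i$ is matched to some $Q_i$ at a vertex $v_i$. Put $P_i'=P_iv_iQ_i$. By stability, no vertex of $Q_i$ after $v_i$ lies on any $P_jv_j$. The lemma follows.
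\end{proof}

\begin{lemma}\label{lem:exchange}
Let $U,U'$ be disjoint sets of vertices of degree~$1$, and let $\cA,\cB$ be edge-disjoint linkages of $U$--$U'$-paths with $|\cA|\ge|\cB|$. Let $p$ be an end of a path in $\cB$. Then the union of $\cA$ and $\cB$ contains edge-disjoint linkages $\cA',\cB'$ of $U$--$U'$-paths such that $|\cA'|=|\cA|$, $|\cB'|=|\cB|$, and $p$ is an end of a path in $\cA'$.
\end{lemma}

\begin{proof}
Direct the paths from $U$ to $U'$, and paint $\cA$ red and $\cB$ blue. Form a bipartite graph with an edge $u^+v^-$ for every directed edge $uv$. For every inner vertex $v$ that lies in only one of the linkages, add an auxiliary edge $v^+v^-$ in the colour of the other linkage. Each copy of an inner vertex now has one red and one blue edge. This remains true if we swap the colours on some components. After such swaps, the original edges of either colour therefore form a linkage of $U$--$U'$-paths and possibly some cycles, which we discard.

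Swapping on a component changes the sizes of the linkages only if the component is a path from $U$ to $U'$. The two end-edges of such a path have the same colour, and the number of red-ended paths exceeds the number of blue-ended ones by $|\cA|-|\cB|\ge0$. Swap on the component of $p$. If it is a path from $U$ to $U'$, then swap on a red-ended path as well.
\end{proof}

\section{Surfaces}

Surfaces are compact and connected. Their boundary components are \emph{cuffs}, and an \emph{interval} is a closed segment of a cuff.

Fix an $\ell$-task in a graph $O$. A \emph{frame} $(O,\Sigma)$ arises by identifying some non-terminal vertices of degree at most~$1$, the \emph{ports}, with distinct boundary points of a surface $\Sigma$. A \emph{curve} is a simple curve through the interior of $\Sigma$ between two ports. A \emph{solution} is a routing that may use, besides the edges of $O$, curves with pairwise distinct ends as extra edges. The curves are in general position. Removing them breaks the paths of the solution into paths of $O$, its \emph{arcs}.

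A solution is \emph{clean} if no two of its curves cross. If the task has several colours, a solution is \emph{loose} if no two curves of equal colour cross. If the task has only one colour, then every solution counts as loose. The \emph{size} of a solution is the number of curves plus the number of crossings. A \emph{subsolution} of $S$ is a solution that uses only those edges of $O$ that $S$ uses; its curves may be new. Note that a subsolution has no new hubs.

This section is devoted to the following lemma.

\begin{lemma}\label{lem:key}
There is an $N=N(\ell)$ such that every clean solution in a frame on a disc has a clean subsolution of size at most $N$.
\end{lemma}

In the proof we may assume that there is an $N_0=N_0(\ell)\geq1$ such that
\claim{eq:loose}{every loose solution, on any surface, has a loose subsolution of size at most $N_0$.}
Indeed, \eqref{eq:loose} is trivial for one colour: keep the first and the last arc of each path, and join them by straight segments in a disc that touches the boundary at their ports. So our proof will establish Lemma~\ref{lem:key} for one colour.

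This in turn implies~\eqref{eq:loose} for several colours. Cut $\Sigma$ open to a disc. Whenever a curve is cut, make the two new ends ports and join them by a new edge of $O$. Apply Lemma~\ref{lem:key} to each colour separately, draw all curves as straight segments, and close the cuts again. We obtain at most $\ell N$ curves and $(\ell N)^2$ crossings. A second run of the proof then gives Lemma~\ref{lem:key} in general.

\subsection{Shortcuts}

Solutions with few curves can be made to avoid most of the graph.

\begin{lemma}\label{lem:shortcut}
Suppose that every clean solution in $(O,\Sigma)$ has a clean subsolution of size at most $m$, where $m\geq 1$, and let $S$ be a clean solution.
\begin{enumerate}[\rm (i)]
\item Let $\cD$ be a set of disjoint connected subgraphs of $O$, each containing a port. Then some clean solution $S'$ of size at most $m$ with $\hub(S')\subseteq\hub(S)$ meets at most $5\ell m$ members of $\cD$.
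\item There is a clean solution $S'$ with $\hub(S')\subseteq\hub(S)$, and a set of at most $5\ell m$ vertices that meets every path in $O$ from $\hub(S')$ to a port.
\end{enumerate}
The same holds with ``loose'' in place of ``clean'' throughout.
\end{lemma}

\begin{proof}
(i) Among the solutions of the given kind without new hubs, choose $S'$ with as few edges of $O$ outside $\bigcup\cD$ as possible. By passing to a subsolution we may assume that $S'$ has size at most $m$. Then at most $2m$ members of $\cD$ contain a used port, and the curves divide $\Sigma$ into at most $2m+1$ regions.

In every other member $D$ that meets $S'$, choose a path $Q_D$ from a port to a first vertex $x_D$ of $S'$. If there are more than $\ell(2m+1)$ such members, then two of them, $D$ and $D'$, have their ports in the same region, and have $x_D$ and $x_{D'}$ on the same path $P$ of $S'$. Replace $x_DPx_{D'}$ by $Q_D$, a curve within that region, and $Q_{D'}$. This creates neither hubs nor crossings. The discarded subpath leaves $D$ along an edge of $O$ outside $\bigcup\cD$, which contradicts the choice of $S'$.

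(ii) Choose $S'$ with $\hub(S')\subseteq\hub(S)$ minimal. If there were more than $5\ell m$ disjoint paths from $\hub(S')$ to the ports, then (i) would give a solution that misses one of them and thus has fewer hubs. Now apply Menger's theorem.
\end{proof}

\subsection{Removing crossings}

A \emph{band} of \emph{width} $w\geq 2$ consists of disjoint paths $Q_1,\dots,Q_w$ in $O$ between the ports of two disjoint intervals, such that their ends occur in this order on both intervals. We take the intervals minimal and call their union the \emph{span} of the band. Two bands are \emph{disjoint} if their paths and their spans are. To \emph{glue} a band, attach a rectangle to $\Sigma$ along the two intervals, such that one free side joins the ends of $Q_1$ and the other joins the ends of $Q_w$. The vertices in the span cease to be ports.

\begin{lemma}\label{lem:unglue}
For all $\Sigma$, $b$ and $m$ there is a $w$ with the following property. Glue at most $b$ disjoint bands of width at least $w$ in $(O,\Sigma)$. If the new frame has a clean solution of size at most $m$ that avoids the paths of the bands, then $(O,\Sigma)$ has a clean solution of size at most $m+w$ that consists of the same arcs and some paths of the bands.
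\end{lemma}

\begin{proof}
Up to homeomorphism, there are only finitely many ways to attach at most $b$ rectangles to $\Sigma$ and to mark at most $m$ pairs of boundary points. Whenever the pairs can be joined by disjoint curves, fix one such system that meets each rectangle only in parallel passages from one interval to the other. Let $w$ bound the total number of passages in each of these systems. Redraw the solution accordingly, and replace the passages by paths of the bands, in the same order.
\end{proof}

A \emph{jump} at a cuff $c$ is a path in $O$ from a port on $c$ to a port on another cuff. A \emph{cross} at $c$ is a pair of edge-disjoint paths in $O$ whose ends are ports that alternate on $c$. If the task has only one colour, we require the two paths to be disjoint. Jumps and crosses are \emph{devices}.

\begin{lemma}\label{lem:uncross}
There is an $M=M(\ell)$, and for every $\Sigma$ there is a $w$, with the following property. Glue at most $2M$ disjoint bands of width at least $w$ in $(O,\Sigma)$. Suppose that the new frame has devices at $M$ distinct cuffs, that these avoid the paths of the bands, and that their union has maximum degree at most $2\ell$.

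If $S$ is a loose solution in $(O,\Sigma)$, then $(O,\Sigma)$ has a clean solution of size at most $2N_0+w$ in which every hub is a hub of $S$ or lies on both paths of one of the crosses. If there are no bands, then the size is at most $2N_0$.
\end{lemma}

\begin{proof}
Here ``many'' stands for a number that depends only on $\ell$ and $M$ and tends to infinity with $M$.

We first find many \emph{disjoint} devices at distinct cuffs. If no component of the union of the devices meets more than $\sqrt M$ of them, we pick them greedily. Otherwise the union contains a tree with ports on many cuffs; mark one port on each. In a rooted tree of maximum degree at most $2\ell$, a minimal branch with at least two marked vertices has at most $2\ell+1$ of them. By repeatedly removing such branches we obtain many disjoint paths between marked ports, and these are jumps.

Apply Lemma~\ref{lem:shortcut}~(i) and~\eqref{eq:loose} in $(O,\Sigma)$, where $\cD$ consists of the components of these devices and the paths of the bands. We obtain a loose solution $S'$ of size at most $N_0$. Undo the gluing of every band for which $S'$ meets a path or uses a port in the span. Each such band affects at most two cuffs. Discard the devices at affected cuffs, those at cuffs with a used port, and those that meet $S'$. The number of discarded devices is bounded in terms of $\ell$, so many remain. Moreover, $S'$ is a solution on the surface $\Sigma'$ in which the other bands are still glued. By Lemma~\ref{lem:unglue} it suffices to remove the crossings in $\Sigma'$, with two additional curves for each.

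Cuffs that contain no end of a curve can be moved anywhere. More precisely, if we cap them with discs and open equally many holes elsewhere, then the result is homeomorphic to $\Sigma'$ by a map that fixes the other cuffs.

If $N_0$ crosses remain, move one of their cuffs onto each crossing, and lead the two curves through the two paths of the cross. This is allowed, as the curves have different colours or the paths are disjoint.

Otherwise many jumps remain. A digraph of out-degree at most~$1$ without loops is $3$-colourable, so we can keep a third of the jumps such that none ends on the cuff at which another one starts. The curves divide $\Sigma'$ into at most $2N_0+1$ regions. Hence $2N_0$ of these jumps end in the same region, and we join their ends in pairs by disjoint curves within it. We obtain $N_0$ disjoint tunnels between $2N_0$ otherwise unused cuffs. At each crossing, move the two cuffs of a tunnel onto one of the curves, just before and just after the crossing, and lead this curve through the tunnel.
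\end{proof}

\subsection{Shallow frames}\label{sec:shallow}

A clean solution is \emph{reduced} if $O$ is the union of its arcs and no arc joins two ports that are consecutive on a cuff. Such an arc can be replaced by a curve close to the boundary, which merges with the two adjacent curves. By doing so repeatedly, and deleting all unused parts of $O$, we can reduce any clean solution. Note that $O$ then has maximum degree at most $2\ell$.

A frame has \emph{depth} at most $d$ if, for every interval $J$, at most $d$ edges of $O$ separate the ports in $J$ from all other ports.

\begin{lemma}\label{lem:shallow}
For all $\Sigma$ and $d$ there is an $N_1$ such that every clean solution in a frame on $\Sigma$ of depth at most $d$ has a clean subsolution of size at most $N_1$.
\end{lemma}

The plan is to cut a long stretch out of the solution and to bridge the gap by curves along the boundary. These curves arrive in the wrong order, and we need to sort them. That a permutation can be undone by repeating it is also used in the proofs of the unique linkage theorem~\cite{KW,RS09}. Here, however, it may be repeated only after the colours have been restored.

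\begin{proof}
In this proof, ``bounded'' means bounded in terms of $\ell$, $\Sigma$ and $d$. Take a clean subsolution with as few curves as possible and delete the unused parts of~$O$. The solution is then reduced. Suppose that it has very many curves.

\medskip\noindent\emph{Finding a ladder.}
A \emph{ladder} is a rectangle in $\Sigma$ that meets the boundary in two opposite \emph{sides}, and that is divided into \emph{boxes} $1,\dots,n$ by \emph{rungs} $a_0,\dots,a_n$. The rungs run from side to side and avoid all curves, $a_0$ and $a_n$ bound the rectangle, and every box contains a curve. Any subsequence of the rungs defines a \emph{subladder}.

We may assume that there is a ladder with as many boxes as we wish. To see this, call a curve trivial if it bounds a disc together with an interval. (If $\Sigma$ is a disc, take the part that avoids a fixed boundary point.) These discs are nested or disjoint. The non-trivial curves, being disjoint, fall into a bounded number of classes of parallel curves. Many parallel curves, or many nested discs, yield a long ladder. If there are neither, then many of the discs follow each other along a cuff with no port between them. We then open a thin hole that runs alongside these discs, and use it as the second side of a ladder. A solution on the surface with this hole is also a solution on $\Sigma$.

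We will make the ladder homogeneous with the following observation.
\claim{eq:hom}{Assign to all $i<j$ a subset $F(i,j)$ of a set of bounded size, such that $F(i',j')\subseteq F(i,j)$ whenever $i\le i'<j'\le j$. If $n$ is large enough, then $F$ is constant on a long subladder.}
Indeed, split the ladder into the desired number of equally long parts. Either each part has the same value as the whole, or we continue in a part with a smaller value. The latter happens a bounded number of times.

\medskip\noindent\emph{Levels.}
For an interval $J$, consider the vertex sets of $O$ whose ports are exactly those in $J$. Among those left by the fewest edges, let $V(J)$ be a minimal one. At most $d$ edges leave $V(J)$. Submodularity and posimodularity of edge cuts show that $V(J)\subseteq V(J')$ if $J\subseteq J'$, and that $V(J)\cap V(J')=\emptyset$ if $J\cap J'=\emptyset$.

Fix a side $I$ of the ladder, read from left to right. We will only change the solution within $V(I)$, so that the two sides can be treated independently. Let $V_i=V(J_i)$, where $J_i$ is the part of $I$ between $a_0$ and $a_i$. Each rung keeps its set when we pass to a subladder. The \emph{level} of a vertex is the least $i$ such that it lies in $V_i$, or $n+1$ if there is none. Let $O_i$ be the subgraph induced by level $i$, and $O_*$ the one induced by levels $1,\dots,n$. For $1\le i\le n$, the ports in $O_i$ are the ports of $I$ in box $i$.

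An \emph{$(i,j)$-traversal} is a subpath of an arc with one end in $V_i$, the other end outside $V_j$, and all inner vertices in $V_j\setminus V_i$. The $(i,j)$-traversals are edge-disjoint, so there are at most $d$. Their number does not decrease when $[i,j]$ shrinks. By~\eqref{eq:hom} we may assume that this number is the same for all $i<j$, that $O_*$ contains no terminal, and that $I$ has ports either in every box or in none. On a side without ports there is nothing to do, so assume the former.

Let $T_1,\dots,T_m$ be the $(0,n)$-traversals, directed away from $V_0$. Each of them contains exactly one $(i,j)$-traversal for all $i<j$, and there are no others. We keep these paths when passing to further subladders. Hence:
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} After a vertex of level greater than $i$, all vertices of $T_a$ have level at least~$i$.
\item\label{L2} On a subpath of an arc that is edge-disjoint from $T_1,\dots,T_m$, any two levels differ by at most~$1$.
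\end{enumerate}
A \emph{chord} is an arc with both ends on $I$ that contains no $T_a$. The ends of each $T_a$ have levels $0$ and $n+1$. So~\ref{L2} implies:
\begin{enumerate}[label=(L\arabic*),resume]
\item\label{L3} Every edge with an end in one of the levels $2,\dots,n-1$ lies on a chord or on some $T_a$, and every port in these levels is an end of a chord.
\end{enumerate}

A chord \emph{opens} at its left end and \emph{closes} at its right end. A \emph{valley} is a point of $I$ between a closing port and an opening port that immediately follows it. By~\ref{L2} and~\ref{L3}, for $2\le i\le n-4$ there is a closing port in box $i$ or $i+1$, and an opening port in box $i+2$ or $i+3$. After discarding the two end boxes and merging the others in groups of four, we may thus assume that each box $i$ contains a valley. Let $g_i$ be the first. As the depth is at most $d$, no more than $d$ consecutive ports are all opening or all closing. So at most $2d$ ports of box $i$ precede $g_i$. Moreover, at most $d$ chords open before $g_i$ and close after it.

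\medskip\noindent\emph{Moves.}
A \emph{move} is a proper family of $p\le2d$ paths of $O$, each from a port of $I$, its \emph{entry}, to another port of $I$, its \emph{exit}, such that all entries precede all exits. The colours are colours of the task, but need not agree with the solution. The \emph{in-word} lists the paths by their entries from left to right, and the \emph{out-word} lists them by their exits from right to left. The \emph{type} of the move consists of the sequence of colours in the in-word and the permutation that turns the in-word into the out-word. A type can be \emph{applied} to any word of labels, or of colours, whose first $p$ letters have the right colours; it permutes these letters.

The meaning is as follows. Let parallel curves run along $I$ from left to right, and list them starting with the one nearest to $I$. Then the first $p$ curves can be led through the move without any crossings, and this applies its type to the list.

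Let $\Pi$ be the set of types of moves in $O_*$. Call $T_a$ \emph{attached} if $O_*$ contains a path from $T_a$ to a port. By a second application of~\eqref{eq:hom} we may assume:
\begin{enumerate}[label=(L\arabic*),resume]
\item\label{L4} Each of $O_1,\dots,O_n$ contains a move of every type in $\Pi$, and a path from every attached $T_a$ to a port.
\end{enumerate}

Put $r=d^2+4$, and let $r+1<i<n-r$. We define a move $\cF_i$. Split each attached $T_a$ at its first vertex $v_a^i$ of level greater than $i$. In each of the $d^2$ levels $i+4,\dots,i+r-1$ choose a path from an attached $T_a$ to a port, such that every attached $T_a$ is served at least $d$ times. These paths are disjoint. Lemma~\ref{lem:exit} diverts the parts of the attached $T_a$ that follow $v_a^i$ to distinct ports. We call the resulting paths the \emph{forward paths} at $i$. In the same way, the levels $i-r+1,\dots,i-4$ divert the parts that precede $v_a^i$ and yield \emph{backward paths} from $v_a^i$ to ports. By~\ref{L1}, all these paths lie in the levels $i-r,\dots,i+r$.

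Let $\cF_i$ consist of the union of the backward and the forward path for each attached $T_a$, and of the chords that open before $g_i$ and close after it. Its paths inherit their labels and colours from the solution. In the levels $i-3,\dots,i+3$ they follow the solution. Hence $\cF_i$ is a move, and it stays proper if we add further chords that lie in these levels. The crucial claim is:
\claim{eq:colours}{if $y$ is a multiset of colours contained in that of $\cF_i$, then any ordering of $y$ can be turned into any other by applying types in $\Pi$.}
We use induction on $|y|$. By induction, all letters but the last can be rearranged at will. Let $c^*$ be a most frequent colour in $y$, and let $c$ be any other colour in~$y$. It suffices to find two moves in $O_*$ with colour multiset $y$, one that changes the last letter from $c$ to $c^*$, and one that changes it from $c^*$ to $c$.

Let $\beta$ be the first chord that closes after $g_i$. Since $g_i$ is a valley, the port just before the right end of $\beta$ lies after $g_i$, and a chord $\alpha$ opens there. Thus $\alpha\notin\cF_i$, and $\alpha\ne\beta$ as the solution is reduced. The family $\cF_i\cup\{\alpha,\beta\}$ is proper, and all its entries precede all its exits. The last entry belongs to $\alpha$ and the first exit belongs to $\beta$.

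Choose a subfamily of $\cF_i$ with colour multiset $y$. We arrange that the exit of $\beta$ is used by colour $c^*$. If $\beta$ lies in the subfamily and has another colour, apply Lemma~\ref{lem:exchange} to the colour classes of $c^*$ and of $\beta$; this is possible by the choice of~$c^*$. If $\beta$ is not in the subfamily, apply the lemma to the class of $c^*$ and to $\cB=\{\beta\}$, and discard $\cB'$. The resulting family is edge-disjoint from $\alpha$. Now apply the lemma to the class of $c$, to $\cB=\{\alpha\}$ and to the entry of $\alpha$, and again discard $\cB'$. We obtain a move with colour multiset $y$ whose last entry has colour $c$ and whose first exit has colour $c^*$. This is the first of the two moves. The mirror image of the argument, which starts with the last chord that opens before $g_i$, gives the second. This proves~\eqref{eq:colours}.

From now on we read the in-word and the out-word of $\cF_i$ as words of labels. We deduce that
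\claim{eq:undo}{the out-word of $\cF_i$ can be turned into its in-word by applying at most $\ell^{2d}$ types in $\Pi$.}
Let $\mu\in\Pi$ be the type of $\cF_i$. By~\eqref{eq:colours}, some sequence $\sigma$ of types turns the colours of the out-word into those of the in-word. Applying $\sigma$ and then $\mu$ restores the colours of the out-word, so this can be repeated. It always performs the same permutation of positions, and hence we eventually return to the out-word. Just before the last application of $\mu$ we have the in-word. A shortest sequence repeats no word, which proves~\eqref{eq:undo}.

\medskip\noindent\emph{Shortening the solution.}
Record for box $i$, on each side with ports, the two words of $\cF_i$ and the sequence of labels of the ports in the box before $g_i$. There is a bounded number of possible records. So there are boxes $i<j$ with equal records and $j-i>2r+10d\ell^{2d}$. Remove all curves in the boxes $i,\dots,j-1$, and do the following on each side with ports.

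Delete the chords with both ends between $g_i$ and $g_j$. In each attached $T_a$, replace the part between $v_a^i$ and $v_a^j$ by its forward path at $i$ and its backward path at $j$. The remaining chords, and the remaining outer parts of the attached $T_a$, avoid the levels $i+2,\dots,j-2$. An unattached $T_a$ avoids every path in $O_*$ that contains a port. Hence the arcs still form a proper family. Their ends between $g_i$ and $g_j$ are exactly the exits of $\cF_i$ and the entries of $\cF_j$.

By~\ref{L3}, the levels strictly between $i+r$ and $j-r$ are now met only by unattached $T_a$. With~\ref{L4}, place moves of the types given by~\eqref{eq:undo} in successive levels of this range. Draw parallel curves close to $I$ from the exits of $\cF_i$, through these moves, to the entries of $\cF_j$. As $\cF_i$ and $\cF_j$ have the same in-word, the labels match. Finally, detach the old curves from the ports of box $j$ before $g_j$. Extend them to the left, further from $I$ than the new curves, to the corresponding ports of box $i$ before $g_i$. Again the labels match, and no curves cross.

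The arcs and curves with a given label now form a path between the two terminals, and possibly some cycles, which we discard. We have found a clean subsolution. On each side it uses at most $6d+4d\ell^{2d}<j-i$ ports between $a_{i-1}$ and $g_j$. Previously the two sides together had at least $2(j-i)$ used ports there. So the number of curves has dropped, a contradiction.
\end{proof}

\subsection{Deep frames}

If the depth is large, we enlarge the surface. This kind of induction is familiar from proofs of the graph minor structure theorem, see~\cite{KTW20}; linkages on discs with strips are also used in~\cite{GHR}.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $\phi(\Sigma)$ be twice the Euler genus of $\Sigma$ plus its number of cuffs. We consider reduced solutions in which every cuff has a port, and show that they have clean subsolutions of size bounded in terms of $\ell$. This suffices: we may always reduce a solution and cap the cuffs without ports, as curves can afterwards be pushed off the caps. If no port is left, there is nothing to prove.

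If the Euler genus exceeds $2\ell$, then $\Sigma$ has $\ell$ handles. We keep the first and the last arc of each path and join them through a handle of their own. Next, suppose that there are at least $M+2\ell$ cuffs. At least $M$ of them are not joined to a terminal by an arc. As the solution is reduced, each of these has an arc to another cuff or two arcs with alternating ends. Lemma~\ref{lem:uncross} yields a clean subsolution of size at most $2N_0$.

This settles all large values of $\phi$, and leaves finitely many surfaces. We treat them by downward induction on $\phi$. Let $m$ be a bound that is valid for all values greater than $\phi(\Sigma)$. Let $w$ be large enough for Lemma~\ref{lem:uncross}, and for Lemma~\ref{lem:unglue} with $b=1$. Put $w'=w+32M$.

By Lemma~\ref{lem:shallow} we may assume that the depth is as large as we wish. Since degrees are at most $2\ell$, Menger's theorem gives many disjoint paths from the ports of some interval to other ports. Many of them end on the same cuff, and the Erd\H os--Szekeres theorem yields a band $\cQ$ of width $5w'(3M+2\ell)$. Split it into $3M+2\ell$ consecutive \emph{blocks}, and each block into five consecutive bands $\cA_1,\dots,\cA_5$ of width $w'$. The \emph{centre} of the block is the span of $\cA_3$, and its \emph{core} is the span of $\cA_2\cup\cA_3\cup\cA_4$. Gluing $\cA_2$ and $\cA_4$ creates a cuff that contains the centre and no port outside the core. Gluing $\cA_1$ and $\cA_5$ creates a cuff that contains the core.

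For each port $p$ in a centre we define a connected graph $H_p\subseteq O$. If the arc of $p$ has no hub, then it is a component of $O$, and we let $H_p$ be this arc. Otherwise, let $x$ be its hub nearest to $p$. This arc and a second arc through $x$ give four edge-disjoint paths from $x$ to ports or terminals. Stop each as soon as it has met four paths of $\cQ$, and call the results \emph{legs}. The leg towards $p$ meets at most one path of $\cQ$, as its inner vertices have degree~$2$; so it reaches $p$. Let $H_p$ be the union of the legs and the paths of $\cQ$ that they meet. In either case, $H_p$ meets at most $16$ paths of $\cQ$.

Discard a block if one of its graphs $H_p$ contains a terminal that lies in no such graph of another block. At least $3M$ blocks remain. Each of them falls under the first applicable case below.
\begin{enumerate}[(a)]
\item \emph{Some $H_p$ contains a terminal or a port outside the core.} Then $H_p$, or its union with a graph $H_{p'}$ of another block, contains a path from $p$ to a port outside the core.
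\item \emph{Some $H_p$ contains a hub.} Then $H_p$ has four edge-disjoint paths from $x$ to ports. Indeed, any three edges miss one of the legs, and this leg ends in a port or meets a path of $\cQ$ that misses these edges too. We pair the four paths so as to obtain a cross at the cuff between $\cA_1$ and $\cA_5$.
\item \emph{Two of the arcs $H_p$ form a cross at that cuff.}
\item \emph{None of the above.} The paths of $\cA_3$ are among the arcs $H_p$. No arc $H_p$ alternates with the first or last of them, so all have both ends in the centre. None has both ends in the same interval, since an innermost such arc would join consecutive ports. Thus the arcs $H_p$ form a band of width at least $w$ that has no hubs and uses all ports in its span.
\end{enumerate}

Suppose first that (d) does not occur. Then each of $3M$ blocks provides a path or a cross that meets at most $32$ paths of $\cQ$. By $3$-colouring as before, we choose $M$ blocks such that no path from (a) ends in the span of another chosen block. Remove from their bands all paths that meet the chosen paths and crosses; the widths remain at least $w$. Glue $\cA_2$ and $\cA_4$ in case (a), and $\cA_1$ and $\cA_5$ otherwise. We have devices at $M$ distinct cuffs, and Lemma~\ref{lem:uncross} finishes the proof.

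So suppose that (d) occurs. Glue that band, replace its arcs by curves through the rectangle, reduce, and cap the cuffs without ports. We claim that $\phi$ has increased. Only the cuffs at the rectangle are affected. If the rectangle joins two cuffs, then the Euler genus grows by $2$ and at most two cuffs are lost. If it is attached to one cuff with a twist, then the Euler genus grows by $1$ and at most one cuff is lost. Otherwise it splits a cuff in two, and neither part is capped. For if one were, then its arcs and the adjacent outermost path of the band would pair up the ports of an interval without alternation. One of them would have joined consecutive ports before the gluing, which is impossible.

By induction, the new frame has a clean subsolution of size at most $m$. It avoids the paths of the band, and Lemma~\ref{lem:unglue} completes the proof.
\end{proof}

\section{Clique minors}\label{sec:clique}

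We turn to Theorem~\ref{thm:hubs}, and first deal with tangles that come from a clique minor. Given the branch sets of a $K_t$-minor, call a separation $(A,B)$ \emph{good} if $B\setminus A$ contains a branch set. It then contains all branch sets that avoid $A\cap B$. We need a special case of \cite[(5.3)]{RS95}.

\begin{theorem}[Robertson and Seymour]\label{thm:generic}
Let $Z$ be a vertex set in a graph with a $K_t$-minor, where $t\ge2|Z|$. Suppose that no good separation $(A,B)$ of order less than $|Z|$ has $Z\subseteq A$. Then any disjoint pairs of vertices in $Z$ can be joined by disjoint paths without inner vertices in $Z$.
\end{theorem}

\begin{lemma}\label{lem:clique}
For every $\ell$ there is a $t$ with the following property. Let $S$ be a routing of an $\ell$-task in a graph $G$ with a $K_t$-minor. Then there are a routing $S'$ and a good separation $(A,B)$ of order less than $t$ with $\hub(S')\subseteq\hub(S)\cap A$.
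\end{lemma}

\begin{proof}
Put $a_0=0$, $a_{j+1}=4\ell a_j+8\ell^2$ and $t=10\ell a_{\ell+1}$. The \emph{rank} $\rho(U)$ of a vertex set $U$ is the least order of a good separation $(A,B)$ with $U\subseteq A$, or $t$ if there is none of smaller order. The rank is monotone and subadditive, and single vertices have rank at most~$1$.

Choose $j\le\ell$ such that no path of $S$ has its rank in $(a_j,a_{j+1}]$. Put $a=a_j$ and $b=2\ell a+4\ell^2$. Each path is either \emph{short}, of rank at most $a$, or \emph{long}, of rank greater than $2b$. From both ends of each long path take an initial \emph{segment} of rank exactly $b$. The two segments are disjoint. Let $(A,B)$ be a good separation of least order such that $A$ contains all short paths and all segments, and put $Z=A\cap B$. Then $|Z|\le t/5$.

We have $\rho(Z)=|Z|$. Otherwise a good separation $(A',B')$ of smaller order has $Z\subseteq A'$, and $(A\cup A',B\cap B')$ contradicts the choice of $(A,B)$. By subadditivity, every subset of $Z$ has rank equal to its size.

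Let $(A_0,B_0)$ be a good separation of order at most $\ell a$ with all short paths in~$A_0$. Then $|Z\cap A_0|\le\ell a$. By Menger's theorem, each segment is joined to $Z$ by $b$ disjoint paths in $G[A]$. Those that meet $A_0$ meet $A_0\cap B_0$ or end in $Z\cap A_0$, so at least $4\ell^2$ avoid $A_0$. The vertex sets that can be linked to $Z$ in $G[A\setminus A_0]$ are the independent sets of a matroid. Adding $2\ell$ vertices from each segment in turn, we find disjoint paths to $Z$ in $G[A\setminus A_0]$ such that every segment meets $2\ell$ of them.

Lemma~\ref{lem:exit} diverts the segments to distinct vertices of $Z$. Together with the short paths they form a proper family without new hubs. We complete it to a routing by Theorem~\ref{thm:generic}, applied to $G[B]$ without the edges inside $Z$, and to the branch sets that avoid $Z$.
\end{proof}

\section{Flat walls}\label{sec:wall}

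We use walls, subwalls and flatness as in~\cite{KTW18}. An $R$-wall has $R$ rows and $R$ columns. Its \emph{tangle} consists of the separations $(A,B)$ of order less than $R$ for which $B\setminus A$ contains a row. We need three known results.

\begin{theorem}[Robertson, Seymour and Thomas {\cite[(2.3)]{RST}}]\label{thm:grid}
For every $R$ there is a $\theta$ such that every tangle of order $\theta$ contains the tangle of an $R$-wall.
\end{theorem}

\begin{theorem}[Flat wall theorem {\cite{RS95}, \cite[Theorem 1.5]{KTW18}}]\label{thm:flat}
For every $t$ there is a $z$, and for all $t$ and $r$ there is an $R$, such that the following holds for every $R$-wall in a graph $G$. Either $G$ has a $K_t$-minor in which every branch set meets at least $t$ rows, or there is a set $Z$ of at most $z$ vertices and an $r$-subwall that avoids $Z$ and is flat in $G-Z$.
\end{theorem}

\begin{theorem}[Robertson and Seymour \cite{RS12}]\label{thm:irrelevant}
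For every $p$ there is an $h$ with the following property. Let $\Gamma$ be a plane subgraph of a graph $G$, and let $v$ be a vertex of $\Gamma$ that is surrounded by $h$ disjoint cycles of $\Gamma$. Suppose that all vertices of $\Gamma$ incident with other edges of $G$ lie outside these cycles. If at most $p$ pairs of vertices not in $\Gamma$ can be joined by disjoint paths in $G$, then also in $G-v$.
\end{theorem}

\subsection{Frames in a wall}

Let $W$ be a flat wall in a graph $G$. We recall the standard description by renditions~\cite[Section 1]{KTW18}. Some vertices on the perimeter of $W$, including its pegs, separate a subgraph containing $W$ from the rest of $G$. This subgraph is the edge-disjoint union of \emph{flaps}. Each flap is represented by a closed disc in the plane, its \emph{cell}, with at most three vertices of the flap, its \emph{nodes}, on the boundary. Two flaps, and likewise two cells, meet only in common nodes. All cells lie in a disc, and the separating vertices are nodes on its boundary, in the order of the perimeter.

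Define a plane multigraph $\Gamma$ on the nodes. Whenever a flap contains a path between two nodes that avoids the third, draw an edge between them along the boundary of the cell. A linkage in the flaps whose ends are nodes \emph{projects} to a linkage in $\Gamma$. Conversely, every linkage in $\Gamma$ \emph{lifts} to one with the same ends, because two disjoint paths cannot both use an edge of the same cell.

Let $C$ be the perimeter of a subwall in the interior of $W$. Its projection bounds a disc $\Delta_C$. Let $\In(C)$ be the union of the flaps with cells in $\Delta_C$, and let $\Out(C)$ be the rest of $G$. These graphs are edge-disjoint, and we let them share exactly the nodes on $C$. The part of $W$ strictly inside $C$ avoids $\Out(C)$, and the part strictly outside avoids $\In(C)$. Disjoint nested perimeters have strictly nested discs, and disjoint subwalls have disjoint discs.

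Consider an $\ell$-task with no terminal in $\In(C)$. The frame $F(C)$ has the surface $\Delta_C$ and the graph $\Out(C)$, with $\ell$ new pendant ports at each node of $C$. The ports of one node are consecutive on the boundary, and the nodes follow the order of $C$. Given a routing, we replace each maximal non-trivial subpath in $\In(C)$ by a straight curve between two ports. Disjoint subpaths have disjoint projections in $\Delta_C$, so their curves do not cross. Hence:
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} A routing in $G$ induces a loose solution in $F(C)$ without new hubs. It is clean if the routing has no hub in $\In(C)$. In the same way, if $C'$ is a perimeter strictly inside $C$, then a loose solution in $F(C')$ induces one in $F(C)$ without new hubs.
\end{enumerate}

Put $q=5\ell\max\{N,N_0\}$. A \emph{nest} is a sequence $C_1,\dots,C_n$ of disjoint nested perimeters, starting with the outermost, such that $\In(C_1)$ contains no terminal and a subwall with more than $q$ columns lies strictly inside $C_n$. These columns contain disjoint paths from each $C_j$ with $j<n$ to the nodes of $C_n$. Thus:
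\begin{enumerate}[label=(W\arabic*),resume]
\item\label{W2} If a set $Y$ of at most $q$ vertices avoids $C_j$, where $j<n$, then $C_j$ is joined to a port of $F(C_n)$ by a path that avoids $Y$.
\end{enumerate}

\subsection{Back to the graph}

Curves need not correspond to paths in $G$. If there are no hubs nearby, however, we can do without them. Let $h$ be given by Theorem~\ref{thm:irrelevant} for $p=\ell(q+1)$, and put $n_0=q+h+3$.

\begin{lemma}\label{lem:real}
Let $C_1,\dots,C_{n_0}$ be a nest, and let $S$ be a clean solution in $F(C_{n_0})$ with no hub in $\In(C_1)$. Then $G$ has a routing $S'$ and a separation $(A,B)$ of order at most $q$ such that $\hub(S')\subseteq\hub(S)\cap A$ and $A$ avoids $\In(C_{n_0})$.
\end{lemma}

\begin{proof}
Let $O$ be the graph of the frame. By Lemmas~\ref{lem:key} and~\ref{lem:shortcut}~(ii), we may assume that a set $Y$ of at most $q$ vertices separates $\hub(S)$ from the ports. Choose $j\le q+1$ such that $C_j$ avoids $Y$. Let $K$ be the vertex set of the components of $O-Y$ that contain a hub. By~\ref{W2}, $K$ avoids $C_j$, and hence $\In(C_j)$. All neighbours of $K$ lie in $Y_0=Y\cap V(\Out(C_j))$. So $(A,B)=(K\cup Y_0,V(G)\setminus K)$ is a separation of $G$ of order at most $q$. The set $A$ contains all hubs and avoids $\In(C_j)$.

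Deleting $A$ from $S$ leaves a linkage of at most $\ell(q+1)$ paths. Its ends are terminals or neighbours of $Y_0$, and so they avoid $\In(C_{j+1})$. Let $\Gamma'$ consist of the part of $\Gamma$ given by the cells between the projections of $C_{j+1}$ and $C_{n_0}$, together with the ports, their edges and the curves of $S$. As $S$ is clean, $\Gamma'$ is a plane graph. Our linkage projects to one in $(\Out(C_{j+1})-A)\cup\Gamma'$.

The projections of $C_{j+2},\dots,C_{j+h+1}$ surround all ports. By Theorem~\ref{thm:irrelevant} we may delete the ports one after the other. We obtain a linkage with the same pairs of ends that uses no curve, and lift it to $G-A$. Adding back the vertices of $S$ in $A$ and their edges gives the routing $S'$.
\end{proof}

\subsection{Locating the hubs}

\begin{proof}[Proof of Theorem~\ref{thm:hubs}]
Take $t$ from Lemma~\ref{lem:clique} and $z$ from Theorem~\ref{thm:flat}. Let $q$, $n_0$, $M$ and $w$ be the constants above for $\ell(z+1)$-tasks, with $w$ from Lemma~\ref{lem:uncross} for the disc. Call a subwall a \emph{tile} if it has a fixed size, large enough to contain $n_0$ disjoint nested perimeters, starting with its own, around a $(q+z+1)$-subwall. Let $r$ be large compared with all these numbers, and take $R$ and $\theta$ from Theorems~\ref{thm:flat} and~\ref{thm:grid}.

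Let $\cT$ be a tangle of order $\theta$. It contains the tangle of an $R$-wall. In particular,
\claim{eq:tangle}{a separation $(A,B)$ lies in $\cT$ if $B\setminus A$ meets more than $|A\cap B|$ rows of this wall,}
since one of these rows avoids $A\cap B$. If Theorem~\ref{thm:flat} yields a $K_t$-minor, then we are done by Lemma~\ref{lem:clique}, the minimality of $\hub(S)$, and~\eqref{eq:tangle}.

So let $W$ be a flat $r$-subwall in $G-Z$, where $|Z|\le z$. Deleting $Z$ turns $S$ into a routing of an $\ell(z+1)$-task in $G-Z$ with hub set $X=\hub(S)\setminus Z$. Every routing of this task extends to one of the original task by adding back the deleted vertices and edges. Hence $X$ is minimal for the new task, with which we work from now on. We confine ourselves to the interior of a large subwall of $W$ whose perimeter $C$ has no terminal in $\In(C)$.

Suppose first that some tile has a perimeter $C_1$ with no hub in $\In(C_1)$. By~\ref{W1}, Lemma~\ref{lem:real} applies to the nest in this tile. As $X$ is minimal, the resulting separation has $X\subseteq A$. Then $(A\cup Z,B\cup Z)$ lies in $\cT$ by~\eqref{eq:tangle}, and we are done. It remains to derive a contradiction from the assumption that
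\claim{eq:rich}{$\In(C)$ contains a hub for the perimeter $C$ of every tile.}
In particular, the task now has several colours.

Choose a nest $C_1,\dots,C_n$ with $n=(q+1)(n_0+2)+1$ around a very large subwall. Above $C_1$, place $M$ tiles side by side and far apart, each surrounded by four further perimeters, its \emph{rings}. For each tile choose four columns that start on its innermost ring and run down to the inside of $C_n$. Choose also $w$ nested paths that come up along a column from the inside of $C_n$, pass above the rings along a row, and go down again on the other side. As $r$ is large, we can make these paths disjoint from each other and from the rings and the four columns, and make the configurations of distinct tiles disjoint.

We first clear part of the nest of hubs:
\claim{eq:annulus}{there are consecutive cycles $D_1,\dots,D_{n_0}$ of the nest and a loose solution in $F(D_{n_0})$ whose hubs lie in $X$ and avoid $\In(D_1)$.}
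By~\ref{W1}, \eqref{eq:loose} and Lemma~\ref{lem:shortcut}~(ii), there is a loose solution in $F(C_n)$ whose hubs lie in $X$ and are separated from the ports by a set $Y$ of at most $q$ vertices. Split $C_1,\dots,C_{n-1}$ into $q+1$ runs of $n_0+2$ cycles. For some run $D_0,\dots,D_{n_0+1}$, the graph $\In(D_0)\cap\Out(D_{n_0+1})$ avoids $Y$. Suppose that a hub lies in $\In(D_1)\cap\Out(D_{n_0})$. Following one of its paths, we reach $D_1$ or $D_{n_0}$ without meeting $Y$, and from there a port by~\ref{W2}. This is impossible. Now~\ref{W1} gives~\eqref{eq:annulus}.

Stop all the paths chosen above where they first reach a node of $D_{n_0}$ from the outside, and extend them to ports of $F(D_{n_0})$. These ports occur in the order of the columns. So the $w$ nested paths of a tile form a band. Gluing all $M$ bands creates for each tile a cuff of its own that contains the ports of its four columns.

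We find a cross at this cuff. Let $x$ be a hub given by~\eqref{eq:rich} for the tile. Two paths of the routing pass through $x$. Follow each in both directions up to the first node of the outermost ring. This gives four edge-disjoint legs that share only vertices of $X$, and each leg meets all four rings. Let $H$ be the union of the legs, the rings and the four columns. Any three edges or vertices not in $X$ miss one leg, one ring and one column, and so do not separate $x$ from the four ports in~$H$. By Menger's theorem, $H$ contains four edge-disjoint paths from $x$ to these ports that share only vertices of $X$. Pairing opposite ones, we obtain a cross. Its two paths have no common vertex in $\In(D_1)$, since there $H$ has maximum degree at most~$2$.

These $M$ crosses are disjoint from each other and from the bands. Lemma~\ref{lem:uncross} turns the solution in~\eqref{eq:annulus} into a clean one whose hubs still lie in $X$ and avoid $\In(D_1)$. By Lemma~\ref{lem:real}, there is a routing in $G-Z$ with the same property. But $X$ meets $\In(D_1)$ by~\eqref{eq:rich}, which contradicts the minimality of $X$.
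\end{proof}

\section{Open problems}

The exponent $5$ and the non-uniformity of our algorithms both come from Theorem~\ref{thm:LRSZ}. We expect that a direct algorithm does better.

\begin{question}
Is there a single algorithm that finds $k$ edge-disjoint $H$-expansions, if they exist, in time $f(k,H)\,n^2$ for a computable function $f$?
\end{question}

We have made no effort to keep $\theta$ small, and the repeated use of~\eqref{eq:hom} makes it enormous.

\begin{question}
Does Theorem~\ref{thm:hubs} hold with $\theta=2^{\ell^{O(1)}}$?
\end{question}

\end{document}
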